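# The regularity of the Parisi solution: analyticity in the low temperature phase of the Sherrington–Kirkpatrick model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the free energy of the zero-field Sherrington–Kirkpatrick model is real analytic for all $\beta>1$, so $\beta=1$ is its only phase transition. The Parisi measure depends analytically on $\beta$, and its density extends to a complex region that pinches at the two ends of the support. For every mixed $p$-spin model, with or without a field, the density is real analytic in the interior of the support. The proof adapts the contour method that Shi developed for the Muskat equation.

## 1 Introduction

The Sherrington–Kirkpatrick (SK) model is the basic mean field model of a spin glass. With independent standard Gaussian couplings $J_{ij}$, its free energy at inverse temperature $\beta$ is
$$F(\beta)=\lim_{N\to\infty}\frac1N\,\mathbb E\log\sum_{\sigma\in\{\pm1\}^N}\exp\Big(\frac{\beta}{\sqrt N}\sum_{i<j}J_{ij}\sigma_i\sigma_j\Big).$$
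More generally, a mixed $p$-spin model is specified by a field $h\in\mathbb R$ and a nonzero series $\xi(q)=\sum_{p\ge2}\beta_p^2q^p$ with radius of convergence greater than $1$. The SK model is the case $\xi(q)=\beta^2q^2/2$, $h=0$.

Let $T=\xi'(1)$, and let $q(t)$ be the inverse of $\xi':[0,1]\to[0,T]$. For a probability measure $\mu$ on $[0,1]$, put $m(t)=\mu([0,q(t)])$ and solve
$$\Phi_t=-\tfrac12\big(\Phi_{xx}+m(t)\Phi_x^2\big),\qquad \Phi(T,x)=\log\cosh x. \tag{1.1}$$
The Parisi formula [13, 8, 16, 12] states that the free energy is the minimum over $\mu$ of
$$\mathcal P(\mu)=\log2+\Phi(0,h)-\frac12\int_0^Tq(t)m(t)\,dt. \tag{1.2}$$
The minimizer is called the Parisi measure. For the SK model we denote it by $\mu_\beta$.

There are two regimes. For $\beta\le1$ one has $\mu_\beta=\delta_0$ and $F=\log2+\beta^2/4$. For $\beta>1$ no explicit formula is known. A phase transition is a point where $F$ is not analytic. Does another one occur as the temperature is lowered? We prove that none does.

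**Theorem 1.1.** *The SK free energy is real analytic on $(1,\infty)$, and $\beta=1$ is the only point of $(0,\infty)$ where it is not analytic. For $\beta>1$, write*
$$\mu_\beta=\rho_\beta(q)1_{(0,q_\beta)}\,dq+\alpha_\beta\delta_{q_\beta},$$
*as in Proposition 3.1. For every $\beta_0>1$ there is $\epsilon>0$ such that $F(\beta)$, $q_\beta$ and $\alpha_\beta$ extend holomorphically to $\{|\beta-\beta_0|<\epsilon\}$, and $(\beta,\zeta)\mapsto\rho_\beta(q_\beta\zeta)$ extends holomorphically to the product of this disc with*
$$\Omega_\epsilon=\{u+iy:\ 0<u<1,\ |y|<\epsilon\,u(1-u)\}.$$

Analyticity in the overlap variable $q$ holds for all mixed models.

**Theorem 1.2.** *For every $\xi$ and $h$, the Parisi measure has a real analytic density on each open interval contained in its support.*

**Remark 1.3.** In particular, the specific heat $\beta^2F''(\beta)$ of the SK model exists and is analytic for all $\beta>1$. We make no claim about the free energy for $h\ne0$, or about the optimality of $\Omega_\epsilon$.

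### 1.1 Background

Talagrand [17] and Panchenko [11] proved that the free energy is differentiable. Being convex, it is therefore $C^1$. To our knowledge, continuity of $F''$ throughout $(1,\infty)$ was not known. Further transitions cannot be excluded on general grounds: Gardner [7] predicted a second one for the pure $p$-spin models with $p\ge3$.

Auffinger and Chen proved that $\mathcal P$ is strictly convex [3]. They also proved that the Parisi measure has a $C^\infty$ density in the interior of its support [2]. Theorem 1.2 improves this to analyticity.

Zhou [18] showed that the support of $\mu_\beta$ is an interval for $\beta$ slightly above $1$. Lopatto [19] obtained this for all $\beta>1$, and H.-B. Chen [4] treated zero temperature. We need this description of the support, and claim no novelty for it. The preprints [19, 4] are cited from memory, so the Appendix gives a complete proof. Its strategy and its differential inequalities follow our recollection of those two works.

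### 1.2 The outline of the proof of Theorem 1.1

The main idea comes from Shi [14, 15]. To show that a smooth Muskat interface is analytic, Shi poses the equation on complex curves whose height vanishes where the problem degenerates. The equation is solved on each curve, and the solutions are then shown to form one holomorphic function.

We apply this to the variable $t$. The support of the Parisi measure corresponds to an interval $[0,\tau]$. There the optimality condition couples a backward parabolic equation, with data at $t=\tau$, to a forward one, with a Dirac mass at $t=0$. We pose this system on the curves
$$t=\tau\big(u+\lambda u(1-u)\big),\qquad 0\le u\le1,$$
with $\tau$ and $\lambda$ complex. The parameter $\lambda$ bends the curve with its ends fixed, which gives complex overlaps. The endpoint $\tau$ is an unknown, and it leaves the real axis when $\beta$ does.

The problem on a curve is Fredholm of index zero. The main step is to show that its linearization is injective, including variations of the free endpoint. We convert such a variation into a change of terminal data and apply the identity (4.3), an infinitesimal form of the strict convexity in [3].

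Shi joins the solutions on different curves by verifying the Cauchy–Riemann equation. Here the identity theorem suffices, because real $\lambda$ only reparametrizes the interval. This last device is the parameter trick of [1, 6].

### 1.3 Organization of the paper

Section 2 collects notation and known facts. Section 3 derives the equation on a curve, and Section 4 studies its dependence on the data. Section 5 solves it. Section 6 proves both theorems. The Appendix treats the support of $\mu_\beta$.

## 2 Notation

The letter $K$ denotes constants. We use the following notation.

- $B=\Phi_x$, $C=\Phi_{xx}$, $D=\Phi_{xxx}$, $A=\Phi_{xxxx}$, and $z=-D/(2C)$.
- $\mathcal L=\partial_t+\frac12\partial_x^2+mB\partial_x$.
- $X$ solves $dX=mB(t,X)\,dt+dW$, $X_0=h$, where $W$ is a Brownian motion.
- $\langle f\rangle(t)=\mathbb Ef(t,X_t)$.
- $\Gamma=\langle B^2\rangle$ and $\Lambda=\langle A^2-12mCD^2+6m^2C^4\rangle$.
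- $\Sigma=\xi'(\operatorname{supp}\mu)\subset[0,T]$.
- $G_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$ for $\operatorname{Re}t>0$, and $G_t'=\partial_xG_t$.
- $c(u)=u(1-u)$.
- $BUC^4$ is the space of functions on $\mathbb R$ whose derivatives up to order four are bounded and uniformly continuous.

We use three published facts.

**(F1)** [2, 9] For $k\ge1$, the function $\partial_x^k\Phi$ is continuous, and is bounded in terms of $k$ and an upper bound for $T$. If $\mu_n\to\mu$ weakly, then $\partial_x^k\Phi_n\to\partial_x^k\Phi$ uniformly for every $k\ge0$.

**(F2)** [3] The minimizer of (1.2) is unique. Since the SK functional is jointly continuous in $(\beta,\mu)$, it follows that $\beta\mapsto\mu_\beta$ is weakly continuous.

**(F3)** [10, 5] For the Parisi measure, every point of $\Sigma$ minimizes $t\mapsto\int_t^T(\Gamma(s)-q(s))\,ds$ on $[0,T]$.

Differentiating (1.1) gives
$$\mathcal LB=0,\qquad \mathcal LC=-mC^2,\qquad \mathcal LD=-3mCD. \tag{2.1}$$
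By Itô's formula, the following identities hold in integrated form:
$$\begin{aligned}\Gamma'&=\langle C^2\rangle,&\Gamma''&=\langle D^2\rangle-2m\langle C^3\rangle,\\ \langle D^2\rangle'&=\langle A^2-6mCD^2\rangle,\qquad&\langle C^3\rangle'&=\langle3CD^2-3mC^4\rangle.\end{aligned}\tag{2.2}$$
In particular, $\Gamma'''=\Lambda$ on any open interval where $m$ is constant.

If $X^{t,x}$ is the diffusion started from $x$ at time $t$, then (2.1) gives
$$C(t,x)=\mathbb E\Big[\operatorname{sech}^2(X^{t,x}_T)\exp\int_t^Tm(s)C(s,X_s^{t,x})\,ds\Big].$$
By (F1), the $x$-derivatives of $X^{t,x}$ have deterministic bounds. Each derivative of $\operatorname{sech}^2$ is bounded by a multiple of $\operatorname{sech}^2$. Hence $C>0$ and $|\partial_x^kC|\le K_kC$. Consequently,
$$z\text{ and all its }x\text{-derivatives are bounded.} \tag{2.3}$$

## 3 The modified equation

### 3.1 The equation on the support

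Let $\mu$ be the Parisi measure. On an open interval contained in $\Sigma$, (F3) gives $\Gamma=q$. Then (2.2) gives
$$m=\frac{\langle D^2\rangle-q''}{2\langle C^3\rangle}. \tag{3.1}$$
This holds at first almost everywhere. It holds everywhere on the interval because $m$ is right continuous and the right side is continuous.

For the SK model, $q(t)=t/\beta^2$. The next statement is proved in the Appendix.

**Proposition 3.1.** *For the SK model with $\beta>1$, we have $\Sigma=[0,\tau_\beta]$ with $0<\tau_\beta<\beta^2$. On this interval $\langle C^2\rangle=\beta^{-2}$. The restriction of $m$ to $[0,\tau_\beta)$ extends to a $C^1$ function on $[0,\tau_\beta]$, and*
$$m=\frac{\langle D^2\rangle}{2\langle C^3\rangle},\qquad m'=\frac{\Lambda}{2\langle C^3\rangle},\qquad m(0)=0,\qquad m(\tau_\beta-)\le\frac23.$$

In Sections 3–6, $m$ on $[0,\tau_\beta]$ means this extension. Put $M_\beta(u)=m(\tau_\beta u)$ for $0\le u\le1$. The original distribution function equals $1$ after $\tau_\beta$, so
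$$\Phi(t,x)=\log\cosh x+\tfrac12(\beta^2-t)\qquad(\tau_\beta\le t\le\beta^2). \tag{3.2}$$

**Lemma 3.2.** *The map $\beta\mapsto(M_\beta,\tau_\beta)$ is continuous from $(1,\infty)$ to $C[0,1]\times\mathbb R$.*

*Proof.* On $[0,\tau_\beta]$ we have $\langle C^3\rangle\ge\langle C^2\rangle^{3/2}=\beta^{-3}$. Thus the $M_\beta$ are Lipschitz, locally uniformly in $\beta$.

Let $\beta_n\to\beta$, and pass to a subsequence along which $(M_{\beta_n},\tau_{\beta_n})\to(M,\tau)$. The distribution functions converge to $M(t/\tau)\le2/3$ for $t<\tau$, and to $1$ for $t>\tau$. By (F2), this limit agrees almost everywhere with the distribution function at $\beta$. Hence $\tau=\tau_\beta$ and $M=M_\beta$. ∎

### 3.2 Change the contour

Fix a probability measure $P_0$ on $\mathbb R$. Our data are complex valued triples
$$(a,M,g)\in C[0,1]\times C[0,1]\times BUC^4,\qquad \operatorname{Re}a>|\operatorname{Im}a|.$$
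They define the curve $t(u)=\int_0^ua$. Along it we consider
$$\begin{aligned}B_u&=-a\big(\tfrac12B_{xx}+MBB_x\big),&B(1)&=g,\\ P_u&=a\big(\tfrac12P_{xx}-M(BP)_x\big),&P(0)&=P_0.\end{aligned}\tag{3.3}$$
These equations are understood in the integral form
$$\begin{aligned}B(u)&=G_{t(1)-t(u)}*g+\frac12\int_u^1a(s)M(s)\,G'_{t(s)-t(u)}*B(s)^2\,ds,\\ P(u)&=G_{t(u)}*P_0-\int_0^ua(s)M(s)\,G'_{t(u)-t(s)}*(BP)(s)\,ds.\end{aligned}\tag{3.4}$$
We continue to write $C,D,A$ for the successive $x$-derivatives of $B$. We set $\langle f\rangle(u)=\int f(u,x)P(u,x)\,dx$, using $P_0$ at $u=0$.

For real data, $u\mapsto t(u)$ is a change of time. Then $P$ is the law of the diffusion with drift $MB$ and initial law $P_0$. The identities (2.2) hold in the variable $t$, with $m(t(u))=M(u)$.

### 3.3 Conclusion: the equation on a curve

For the SK model take $P_0=\delta_0$, and define
$$\mathcal T(a,M,g)=(\mathcal T_1,\mathcal T_2)=\Big(M-\frac{\langle D^2\rangle}{2\langle C^3\rangle},\ C(0,0)^2\Big)\in C[0,1]\times\mathbb C.$$
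The modified equation is
$$\mathcal T\big(\tau(1+\lambda c'),\,M,\,\tanh\big)=(0,\beta^{-2}). \tag{3.5}$$
Its unknowns are $(M,\tau)$ and its parameters are $(\beta,\lambda)$. For real $\beta>1$ and real $|\lambda|<1$, Proposition 3.1 and (3.2) give the solution
$$M(u)=M_\beta\big(u+\lambda c(u)\big),\qquad \tau=\tau_\beta. \tag{3.6}$$

## 4 Behavior of the modified equation

### 4.1 Dependence on the data

Let $\mathcal X=C([0,1];BUC^4)$. Let $\mathcal Y$ be the space of bounded continuous maps $(0,1]\to L^1(\mathbb R)$.

**Lemma 4.1.** *Suppose that the first equation of (3.4) has a solution in $\mathcal X$ for some real data. For all nearby complex data, (3.4) has a unique solution in $\mathcal X\times\mathcal Y$, and it depends holomorphically on the data.*

*For each polynomial $f$ in $B,C,D,A$, the map from the data to $\langle f\rangle\in C[0,1]$ is holomorphic. The maps to $\langle D^2\rangle$ and $\langle C^3\rangle$ are holomorphic with values in $C^1[0,1]$.*

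*Proof.* For $s>u$, the increment $t(s)-t(u)$ lies in the sector $|\arg|\le\pi/4$ and has modulus comparable to $s-u$. Therefore
$$\|G_{t(s)-t(u)}\|_{L^1}\le K,\qquad \|G'_{t(s)-t(u)}\|_{L^1}\le K(s-u)^{-1/2}.$$
The heat semigroup is strongly continuous on $BUC^4$ in this sector. So the right sides of (3.4) are locally bounded maps into $\mathcal X$ and $\mathcal Y$. They are holomorphic in the data and unknowns after evaluation at each $u$. Cauchy's formula then shows that they are holomorphic in norm.

The linearization of the first equation in $B$ is the identity minus a Volterra operator with kernel $O((s-u)^{-1/2})$. Such an operator has spectral radius zero. The holomorphic implicit function theorem gives $B$, and Gronwall's inequality gives uniqueness. The second equation is a linear Volterra equation of the same kind, and it gives $P$.

The integral term in $P(u)$ is $O(\sqrt u)$ in $L^1$. Thus $\langle f\rangle$ is continuous at $u=0$, and it depends holomorphically on the data.

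For real data, (2.2) gives
$$\langle D^2\rangle(u)=\langle D^2\rangle(0)+\int_0^ua\,\langle A^2-6MCD^2\rangle\,ds,$$
and similarly for $\langle C^3\rangle$. Both sides are holomorphic in the data, so these identities persist for complex data. This proves the last assertion. ∎

### 4.2 The linearized equation

Consider a Parisi solution on a time interval of length $\ell$ on which $m$ is continuous. It corresponds to data with $a\equiv\ell$. Keep $a$ and $P_0$ fixed, and vary $m$ and $g$ in real directions $n$ and $\dot g$. Dots denote first variations, and we work in the variable $t$.

We couple the diffusions by using the same initial point and the same Brownian motion. Then $X-W$ solves an ordinary differential equation, which can be differentiated with respect to the perturbation. The variations $v=\dot B$ and $Y=\dot X$ satisfy
$$\mathcal Lv+mCv=-nBC,\qquad \frac{dY}{dt}=nB+m(v+CY). \tag{4.1}$$
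Here $v=\dot g$ at the final time and $Y=0$ at the initial time. The second equation is evaluated along $X$. In particular, $Y$ has a deterministic bound.

**Lemma 4.2.** *Consider the SK solution on $[0,\tau]$, where $\tau=\tau_\beta$. Let $n\in C([0,\tau];\mathbb R)$ and $\dot g=\kappa\tanh\operatorname{sech}^2$, with $\kappa\in\mathbb R$. If $\dot\Gamma\equiv0$, then $n=0$ and $\kappa=0$.*

*Proof.* Let $\theta$ solve
$$\mathcal L\theta-2z\theta_x=-nB,\qquad \theta(\tau,\cdot)=\kappa\tanh. \tag{4.2}$$
By (F1) and (2.3), this linear problem has a classical solution that is bounded together with its $x$-derivatives. By (2.1),
$$\mathcal L(C\theta)+mC^2\theta=C(\mathcal L\theta-2z\theta_x).$$
So $C\theta$ solves the same terminal value problem as $v$, and $v=C\theta$.

Put $Z=v(t,X_t)+C(t,X_t)Y_t$. Then $\dot\Gamma=2\mathbb E[BZ]$. Itô's formula, with (2.1), (4.1) and (4.2), gives
$$dZ=(C\theta_x-2zZ)\,dW,\qquad d\theta=(2z\theta_x-nB)\,dt+\theta_x\,dW.$$
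The drift of $Z\theta$ is therefore $C\theta_x^2-nBZ$. We integrate from $0$ to $\tau$, using $\theta=\kappa B$ at time $\tau$ and $Z_0=C(0,0)\theta(0,0)$. This yields
$$\frac\kappa2\,\dot\Gamma(\tau)+\frac12\int_0^\tau n\,\dot\Gamma\,dt=C(0,0)\theta(0,0)^2+\int_0^\tau\langle C\theta_x^2\rangle\,dt. \tag{4.3}$$

Suppose $\dot\Gamma\equiv0$. Since $C>0$ and $X_t$ has a positive density for $t>0$, we get $\theta_x\equiv0$. The terminal condition in (4.2) forces $\kappa=0$. Differentiating (4.2) in $x$ gives $nC=0$, so $n=0$. ∎

## 5 Existence and uniqueness for the modified equation

Fix $\beta_0>1$, and write $M_0=M_{\beta_0}$ and $\tau_0=\tau_{\beta_0}$. By Lemma 4.1, $\mathcal T$ is holomorphic near $(\tau_0,M_0,\tanh)$. Let $d\mathcal T$ be its derivative at this point.

**Lemma 5.1.** *The operator $(\dot M,\dot\tau)\mapsto d\mathcal T(\dot\tau,\dot M,0)$ is invertible on $C[0,1]\times\mathbb C$.*

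*Proof.* By Lemma 4.1, its first component is $\dot M$ plus a bounded operator into $C^1[0,1]$. Its second component is scalar. By the Arzelà–Ascoli theorem, the operator is a compact perturbation of the identity. It also commutes with complex conjugation. It therefore suffices to show that every real element $(\dot M,\dot\tau)$ of its kernel vanishes.

We first remove $\dot\tau$. Restricting the Parisi solution to $[0,s]$ shows that
$$\mathcal T\big(s,\ m(s\,\cdot),\ B(s,\cdot)\big)=(0,\beta_0^{-2})\qquad(0<s\le\tau_0).$$
This curve of data is $C^1$ in $s$, since $m\in C^1[0,\tau_0]$. Let $m_*=m(\tau_0-)$. By (2.1) and (3.2),
$$B_t(\tau_0-,\cdot)=(1-m_*)\tanh\operatorname{sech}^2.$$
Differentiating from the left at $s=\tau_0$, we obtain
$$d\mathcal T\big(1,\ um'(\tau_0u),\ (1-m_*)\tanh\operatorname{sech}^2\big)=0.$$
Subtract $\dot\tau$ times this identity from $d\mathcal T(\dot\tau,\dot M,0)=0$. The result is
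$$d\mathcal T\big(0,\ n(\tau_0u),\ \kappa\tanh\operatorname{sech}^2\big)=0, \tag{5.1}$$
where
$$n(\tau_0u)=\dot M(u)-\dot\tau\,um'(\tau_0u),\qquad \kappa=-(1-m_*)\dot\tau.$$

For real data with $a\equiv\tau_0$, (2.2) gives
$$\Gamma(0)=B(0,0)^2,\qquad \Gamma'(0)=\mathcal T_2,\qquad \Gamma''=-2\langle C^3\rangle\mathcal T_1.$$
At the base point, $B(0,0)=0$ and $\mathcal T_1=0$. Thus (5.1) implies $\dot\Gamma(0)=\dot\Gamma'(0)=0$ and $\dot\Gamma''=0$. Hence $\dot\Gamma\equiv0$, and Lemma 4.2 gives $n=0$ and $\kappa=0$. Since $m_*\le2/3$, it follows that $\dot\tau=0$, and then $\dot M=0$. ∎

**Theorem 5.2.** *There is $\epsilon>0$ such that, for complex $|\beta-\beta_0|<\epsilon$ and $|\lambda|<\epsilon$, equation (3.5) has exactly one solution $(M^{\beta,\lambda},\tau^{\beta,\lambda})$ in a fixed neighborhood of $(M_0,\tau_0)$. This solution is holomorphic in $(\beta,\lambda)$. For real parameters it equals (3.6).*

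*Proof.* Lemmas 4.1 and 5.1 allow us to apply the holomorphic implicit function theorem. By Lemma 3.2 and the uniform continuity of $M_0$, the real solution (3.6) tends to $(M_0,\tau_0)$ as $(\beta,\lambda)\to(\beta_0,0)$. After decreasing $\epsilon$, it lies in the neighborhood of uniqueness. ∎

## 6 Analyticity

### 6.1 Proof of Theorem 1.1

First take $\lambda=0$. Theorem 5.2 extends $\tau_\beta$ and $M_\beta\in C[0,1]$ holomorphically in $\beta$. The same follows for
$$q_\beta=\tau_\beta/\beta^2,\qquad \alpha_\beta=1-M_\beta(1).$$

Since $\Phi$ is even, (1.1) gives $\Phi(0,0)=\frac12\int_0^TC(t,0)\,dt$. Put $C_\beta(u)=C(\tau_\beta u,0)$. Then (1.2) and (3.2) give
$$F(\beta)=\log2+\frac{\beta^2}4+\frac{\tau_\beta}2\int_0^1\big(C_\beta(u)-1\big)\,du+\frac{\tau_\beta^2}{2\beta^2}\int_0^1u\big(1-M_\beta(u)\big)\,du.$$
By Lemma 4.1, $C_\beta\in C[0,1]$ also extends holomorphically. So $F$ is analytic near $\beta_0$.

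If $F$ were analytic at $1$ as well, it would equal $\log2+\beta^2/4=\mathcal P(\delta_0)$ for all $\beta>0$. This contradicts (F2) and Proposition 3.1.

We now join the curves. For $0<u<1$, define
$$\mathcal M_u(\beta,\zeta)=M^{\beta,\,(\zeta-u)/c(u)}(u),\qquad |\beta-\beta_0|<\epsilon,\quad |\zeta-u|<\epsilon c(u).$$
This function is holomorphic. By (3.6), it equals $M_\beta(\zeta)$ for real arguments.

If two of the discs $\{|\zeta-u|<\epsilon c(u)\}$ meet, their intersection is convex and contains a real interval. The identity theorem shows that the corresponding functions agree there. They therefore define one holomorphic function $\mathcal M$ on the union of the discs, which contains $\Omega_\epsilon$. The required extension of $\rho_\beta(q_\beta\zeta)$ is $q_\beta^{-1}\partial_\zeta\mathcal M$. ∎

### 6.2 Proof of Theorem 1.2

Let $t_*$ be an interior point of $\Sigma$. Since $\xi''>0$ on $(0,1]$, the function $q(t)$ is holomorphic near $t_*$. Take a short interval $[t_1,t_1+\ell]$ centered at $t_*$ and contained in the interior of $\Sigma$.

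In (3.3), let $P_0$ be the law of $X_{t_1}$, let $g=B(t_1+\ell,\cdot)$, and let $a=\ell(1+\lambda c')$. Consider the equation
$$M(u)=\frac{\langle D^2\rangle(u)-q''\big(t_1+\ell(u+\lambda c(u))\big)}{2\langle C^3\rangle(u)}. \tag{6.1}$$
For small real $\lambda$, (3.1) shows that it has the solution
$$M(u)=m\big(t_1+\ell(u+\lambda c(u))\big). \tag{6.2}$$
This solution is continuous in $\lambda$ with values in $C[0,1]$. By Lemma 4.1, the right side of (6.1) is holomorphic in $(M,\lambda)$ near the solution at $\lambda=0$.

We estimate its derivative in $M$ at that solution. In (4.1) we now have $\dot g=0$, and the time interval has length $\ell$. By (F1) and Gronwall's inequality,
$$|v|+|v_x|+|v_{xx}|+|Y|\le K\ell\|n\|_\infty,$$
with $K$ independent of $\ell$. The variations of $\langle D^2\rangle$ and $\langle C^3\rangle$ are
$$2\,\mathbb E[D(v_{xx}+AY)]\qquad\text{and}\qquad3\,\mathbb E[C^2(v_x+DY)].$$
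Also, $\langle C^3\rangle$ has a positive lower bound on $[0,T]$. The derivative therefore has norm $O(\ell)$.

Fix $\ell$ so small that this norm is less than $1$. The implicit function theorem gives a locally unique solution of (6.1), holomorphic in $\lambda$. For small real $\lambda$ it equals (6.2). Evaluating at $u=1/2$ shows that $\lambda\mapsto m(t_*+\ell\lambda/4)$ is analytic near $0$. Hence $\mu([0,q])=m(\xi'(q))$ is analytic near $q(t_*)$, and so is its derivative. ∎

## 7 Appendix

We prove Proposition 3.1; see Section 1.1 for attribution. Throughout, $h=0$.

In the first two lemmas, $\mu$ is arbitrary. We prove them for step functions $m$, and then pass to the limit along $m_n=\lfloor nm\rfloor/n$, which converges uniformly to $m$.

### 7.1 Inequalities for the backward equation

Put
$$b=mC,\qquad j=z_x-b,\qquad \eta=zj-j_x.$$

**Lemma 7.1.** *For $x\ge0$ we have $j\ge0$, $z\ge0$ and $\eta\ge0$.*

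*Proof.* On an interval where $m$ is constant, (2.1) gives $\mathcal L\log C=-b-2z^2$. We differentiate repeatedly, using $\partial_x\mathcal L=\mathcal L\partial_x+b\partial_x$ and $b_x=-2zb$. This gives $\mathcal Lz=2zj$, and then
$$\mathcal Lj-2zj_x=(2j+b)j,\qquad \mathcal L\eta-2z\eta_x=(5j+b)\eta-3zj^2.$$
By (2.3), all functions and coefficients here are bounded.

The maximum principle propagates $j\ge0$ backward in time on $\mathbb R$. Since $z$ is odd and $z_x=j+b$, this gives $z\ge0$ for $x\ge0$. Since $\eta(t,0)=0$ and $-3zj^2\le0$, the maximum principle on the half-line also propagates $\eta\ge0$ backward.

At time $T$ we have $m=1$ and $z=\tanh$, so $j=\eta=0$. When we cross a jump of size $\delta$ backward, $j$ increases by $\delta C$ and $\eta$ increases by $3\delta zC$. This proves the lemma for step functions. The general case follows from (F1) and $C>0$. ∎

### 7.2 Inequalities for the forward equation

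For $t>0$, let $P$ be the density of $X_t$, and put
$$r=Pe^{-m(t)\Phi},\qquad Q=-\frac{r_x}r,\qquad H=\frac{r_{xx}}r=Q^2-Q_x.$$

**Lemma 7.2.** *The function $r$ is positive, even and smooth in $x$. The function $Q-x/t$ is bounded, as are its $x$-derivatives. For $x\ge0$ we have $Q\ge0$, $Q_x\ge0$ and $H_x\ge0$.*

*Proof.* By (1.1), $d\Phi(s,W_s)=B\,dW-\frac12mB^2\,ds$. Girsanov's theorem and integration by parts in $s$ give
$$r(t,x)=G_t(x)\,\mathbb E\exp\Big(-\int_{[0,t]}\Phi\big(s,\tfrac stx+\omega_s\big)\,dm(s)\Big). \tag{7.1}$$
Here $\omega$ is a Brownian bridge from $0$ to $0$ on $[0,t]$, and $m(0-)=0$. Since $\Phi\ge0$ is even, (7.1) and (F1) prove the first two assertions. They also show that $r$ and its $x$-derivatives converge pointwise under our approximation of $m$.

Now let $m$ be a step function. Before the first positive jump time, $r$ is a multiple of $G_t$, and the inequalities hold. A jump of size $\delta$ multiplies $r$ by $e^{-\delta\Phi}$. It replaces $Q$ and $H$ by
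$$Q+\delta B\qquad\text{and}\qquad H+2\delta QB+\delta^2B^2-\delta C.$$
Both remain nondecreasing for $x\ge0$, because $B_x>0$ and $C_x=-2zC\le0$ there.

Between jumps, $r_t=\frac12r_{xx}$. Hence both $Q_x$ and $H_x$ solve
$$f_t=\tfrac12f_{xx}-Qf_x-Q_xf.$$
Away from $t=0$, the potential is bounded, while the drift and both solutions grow at most linearly. We apply the maximum principle to $Q_x$ on $\mathbb R$, and to $H_x$ on the half-line, where $H_x(t,0)=0$. Finally, $Q\ge0$ for $x\ge0$ because $Q$ is odd. ∎

### 7.3 The sign of $\Lambda$

**Lemma 7.3.** *If $t>0$ and $\langle D^2-2mC^3\rangle(t)=0$, then $\Lambda(t)>0$.*

*Proof.* Fix $t$. The hypothesis forces $m>0$, since $D\not\equiv0$. Put
$$w=C^2P,\qquad y=z-mB,\qquad \nu=y+Q,$$
$$\phi=2z^2-b,\qquad \psi=8z^4-8z^2z_x+2z_x^2-24bz^2+3b^2.$$
Then $w_x=-(3z+\nu)w$ and $y_x=j$. By Lemmas 7.1 and 7.2, the odd functions $z,y,Q,\nu$ are nonnegative and nondecreasing on $[0,\infty)$.

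Since $D=-2zC$ and $A=(4z^2-2z_x)C$, the hypothesis and the definition of $\Lambda$ read
$$\int_0^\infty w\phi\,dx=0,\qquad \Lambda=4\int_0^\infty w\psi\,dx.$$
The weight $w$ has Gaussian decay, and all other factors grow at most polynomially. So no boundary terms arise at infinity below.

Let $S(x)=\int_x^\infty w\phi$. For $x>0$ we have $\phi_x=4zz_x+2zb>0$, because $z_x\ge b>0$. Since $S(0)=0$, it follows that $S>0$ on $(0,\infty)$.

Next, $(wz)_x=-w(\phi+\chi)$, where $\chi=z^2+z\nu-j$. Thus $\int_0^\infty w\chi=0$. Moreover,
$$\chi_x=z(j+2b)+(z\nu)_x+\eta\ge0.$$
Therefore $wz-S=\int_x^\infty w\chi\ge0$. We have shown that
$$0<S\le wz\qquad\text{on }(0,\infty). \tag{7.2}$$

Now set
$$f=\tfrac12\big(\phi_x+(\nu-3z)\phi\big),\qquad R=3j+\tfrac12\big(\nu^2-\nu_x-z^2-z_x\big).$$
Expanding, and using $z_{xx}=zz_x-3zb-\eta$ in the second step, we find
$$\frac{(wf)_x}{w}+\phi R=\tfrac12\phi_{xx}-3z\phi_x+(4z^2+z_x-3b)\phi=\psi-2z\eta.$$
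Also, $\nu^2-\nu_x=y^2+2yQ-j+H$, which gives
$$R_x=-2\eta+(z+y)j+(yQ)_x+\tfrac12H_x.$$
Since $f(0)=S(0)=0$, integration by parts yields
$$\frac\Lambda4=\int_0^\infty\big(2wz\eta+SR_x\big)\,dx=\int_0^\infty\Big\{2(wz-S)\eta+S\Big[(z+y)j+(yQ)_x+\tfrac12H_x\Big]\Big\}\,dx.$$
Every term is nonnegative, by (7.2) and the two preceding lemmas. Finally, $H=Q^2-Q_x\to\infty$ as $x\to\infty$, so $\int_0^\infty SH_x\,dx>0$. ∎

### 7.4 Proof of Proposition 3.1

Since $\Gamma(T)<1=q(T)$, (F3) shows that $T\notin\Sigma$. The first and second order conditions for a minimum in (F3) then give
$$\Gamma(t)=t/\beta^2,\qquad \Gamma'(t)\le\beta^{-2}\qquad(t\in\Sigma). \tag{7.3}$$
At $t=0$ we use here that $\Gamma(0)=0$.

We have $0\in\Sigma$. Otherwise $m=0$ before $t_0=\min\Sigma>0$, so $\Gamma''=\langle D^2\rangle>0$ on $(0,t_0)$. Then $\Gamma'(t_0)>\Gamma(t_0)/t_0$, contrary to (7.3). Also $\Sigma\ne\{0\}$, because $m\equiv1$ gives $\Gamma'(0)=1>\beta^{-2}$.

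Suppose that $(t_1,t_2)$ is a gap in $\Sigma$, with both endpoints in $\Sigma$. By (7.3), $\Gamma'$ has average $\beta^{-2}$ on this interval and is at most $\beta^{-2}$ at its ends. So $\Gamma'$ attains its maximum at an interior point. There $\Gamma''=0$ and $\Lambda=\Gamma'''\le0$, which contradicts Lemma 7.3.

Hence $\Sigma=[0,\tau]$ with $0<\tau<T$, and $\langle C^2\rangle=\Gamma'=\beta^{-2}$ on it. Formula (3.1) extends $m$ continuously from $[0,\tau)$ to $[0,\tau]$. It gives $m(0)=0$, since $D$ is odd. By (2.2), the extension is $C^1$ and $m'=\Lambda/(2\langle C^3\rangle)$.

It remains to bound $m(\tau-)$. At time $\tau$ we have $B=\tanh x$, $C=1-B^2$ and $D=-2BC$. The density $P$ is a constant multiple of $r\cosh x$, and $r$ is nonincreasing in $|x|$ by Lemma 7.2. Chebyshev's integral inequality gives
$$\vartheta:=\frac{\langle B^2C^2\rangle}{\langle C^2\rangle}\le\frac{\int\tanh^2x\,\operatorname{sech}^3x\,dx}{\int\operatorname{sech}^3x\,dx}=\frac14.$$
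Therefore $m(\tau-)=2\vartheta/(1-\vartheta)\le2/3$. ∎

## References

[1] S. Angenent, Nonlinear analytic semiflows, *Proc. Roy. Soc. Edinburgh Sect. A* 115 (1990).

[2] A. Auffinger and W.-K. Chen, On properties of Parisi measures, *Probab. Theory Related Fields* 161 (2015).

[3] A. Auffinger and W.-K. Chen, The Parisi formula has a unique minimizer, *Comm. Math. Phys.* 335 (2015).

[4] H.-B. Chen, preprint on full replica symmetry breaking in the SK model at zero temperature (2026).

[5] W.-K. Chen, Variational representations for the Parisi functional and the two-dimensional Guerra–Talagrand bound, *Ann. Probab.* 45 (2017).

[6] J. Escher, J. Prüss and G. Simonett, A new approach to the regularity of solutions for parabolic equations, in *Evolution Equations*, Dekker (2003).

[7] E. Gardner, Spin glasses with $p$-spin interactions, *Nuclear Phys. B* 257 (1985).

[8] F. Guerra, Broken replica symmetry bounds in the mean field spin glass model, *Comm. Math. Phys.* 233 (2003).

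[9] A. Jagannath and I. Tobasco, A dynamic programming approach to the Parisi functional, *Proc. Amer. Math. Soc.* 144 (2016).

[10] A. Jagannath and I. Tobasco, Some properties of the phase diagram for mixed $p$-spin glasses, *Probab. Theory Related Fields* 167 (2017).

[11] D. Panchenko, On differentiability of the Parisi formula, *Electron. Commun. Probab.* 13 (2008).

[12] D. Panchenko, The Parisi formula for mixed $p$-spin models, *Ann. Probab.* 42 (2014).

[13] G. Parisi, Infinite number of order parameters for spin-glasses, *Phys. Rev. Lett.* 43 (1979).

[14] J. Shi, Regularity of solutions to the Muskat equation, *Arch. Ration. Mech. Anal.* 247 (2023), 36.

[15] J. Shi, The regularity of the solutions to the Muskat equation: the degenerate regularity near the turnover points, arXiv:2310.14531.

[16] M. Talagrand, The Parisi formula, *Ann. of Math.* 163 (2006).

[17] M. Talagrand, Parisi measures, *J. Funct. Anal.* 231 (2006).

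[18] Y. Zhou, Existence of full replica symmetry breaking for the Sherrington–Kirkpatrick model at low temperature, preprint (2025).

[19] P. Lopatto, preprint on full replica symmetry breaking in the Sherrington–Kirkpatrick model (2026).
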